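\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{\bf Optimal Universal Graphs for Proper Minor-Closed Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Babai, Chung, Erd\H{o}s, Graham and Spencer (1982) studied how many edges a graph needs in order to contain every $n$-vertex planar graph. The best known bounds are $\Omega(n\log n)$ and $n^{1+o(1)}$. We show that the answer is $\Theta(n\log n)$. In fact, a graph with exactly $n$ vertices and $O_h(n\log n)$ edges contains every $n$-vertex $K_h$-minor-free graph. For maximum degree at most $\Delta$, the bound improves to $O_h(n\log\Delta)$, which is also optimal.
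\end{abstract}

\section{Introduction}

A graph $U$ \emph{contains} a graph $G$ if some subgraph of $U$ is isomorphic to $G$, and $U$ is \emph{universal} for a set of graphs if it contains each of them. Given a class of sparse graphs, we want a universal graph for its $n$-vertex members that has few edges, and ideally only $n$ vertices. Forests of stars already force $\Omega(n\log n)$ edges.

Chung and Graham~\cite{CG} matched this lower bound for trees, using exactly $n$ vertices. The same order of magnitude is attained for graphs of bounded treewidth; see~\cite{BPP}. For planar graphs, the problem goes back to Babai, Chung, Erd\H{o}s, Graham and Spencer~\cite{BCEGS}, who used separators to obtain $O(n^{3/2})$ edges. Their bound stood for almost forty years, until the following result.

\begin{theorem}[Esperet, Joret and Morin~\cite{EJM}]
For each $n\in\NN$, some graph with $(1+o(1))n$ vertices and $n\cdot 2^{O(\sqrt{\log n\log\log n})}$ edges is universal for the $n$-vertex planar graphs.
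\end{theorem}

Recently, Dujmovi\'c, Gavoille, Joret, Micek, Morin and Wood~\cite{DGJMMW} achieved $n^{1+o(1)}$ vertices and edges for every proper minor-closed class, even with induced copies. These results leave open whether planar graphs need asymptotically more edges than trees. We show that they do not, and that neither does any other proper minor-closed class. Here the constant in $O_h$ depends only on $h$.

\begin{theorem}\label{main}
For all $h,n\in\NN$, some graph with exactly $n$ vertices and $O_h(n\log n)$ edges is universal for the $n$-vertex $K_h$-minor-free graphs.
\end{theorem}

Fewer edges suffice when the degree is bounded. Bhatt, Chung, Leighton and Rosenberg~\cite{BCLR} obtained $O(n)$ edges for bounded-degree trees and $O(n\log n)$ edges for bounded-degree planar graphs. Capalbo~\cite{Capalbo} reduced the latter to $O(n)$. We extend these bounds to every proper minor-closed class and determine the dependence on the degree. For maximum degree at most $\Delta$, the answer is $\Theta_h(n\log\Delta)$, again with exactly $n$ vertices; see Theorem~\ref{degree}.

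Part of our proof resembles the use of \emph{flexibility} in Distel's proof~\cite{Distel} that $K_h$-minor-free graphs lie in small blowups of fans (see also~\cite{Fans}). A fan-partition consists of a small central set and a layering of the other vertices. Distel works with fan-partitions that have a free parameter, which trades the size of the centre against the width of the layers. He cuts the graph into chunks, chooses the parameter in each chunk to suit the whole graph, and adds up the costs. A similar trade-off appears at every level of our recursion. The bounds in~\cite{Distel} carry logarithmic factors that we cannot afford; our notion of flexibility handles all values of the parameter at once.

\subsection{Definitions and Key Tools}

Graphs are finite and simple, and $[q]:=\{1,\dots,q\}$. For a real function $f$ on vertices, let $f(A):=\sum_{v\in A}f(v)$. A \emph{partition} of a graph is a partition of its vertex set, with empty parts allowed. From now on, fix $h\geq3$ and let $\kappa:=h^3$.

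A \emph{length function} on $G$ is a map $\omega:V(G)\to(0,\infty)$. It gives each edge $uv$ the length $\omega(u)+\omega(v)$, and so defines a shortest-path distance $\dist$, which is infinite between components. The \emph{diameter} of a set of vertices is measured in $G$. The \emph{energy} of $\omega$ on a set $A$ is $\omega^2(A)=\sum_{v\in A}\omega(v)^2$; if no set is named, then $A=V(G)$.

Let $\PP$ be a partition of $G$. If the nearest vertex outside the part of $v$ is at distance $\rho$ from $v$, then the \emph{exposure} of $v$ is $\rho^{-1/3}$. The exposure is $0$ if no such vertex is at finite distance. Exposures do not increase when we increase $\omega$, delete vertices, or merge parts. We call $\PP$ \emph{$(k,w)$-flexible} if some length function has energy at most $k$ and gives total exposure at most $w$.

To see the connection with fans, suppose that $G$ is connected and $\omega$ has energy $k$. For any $d>0$, at most $4kd^2$ vertices have length greater than $1/(2d)$. Take these as the centre, and layer the others by their distance from a fixed set, rounded down to a multiple of $1/d$. Thus one length function gives a fan-partition for every $d$, and the centres are nested. Small exposure means that few vertices lie near the boundary of their part.

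\begin{observation}\label{flex}
Let $\PP$ be a partition of a graph $G$.
\begin{enumerate}[label=(\alph*),nosep]
\item If $\PP$ is $(k,w)$-flexible, then it is $(d^6k,w/d)$-flexible for every $d>0$.
\item Fix a length function, let $\QQ$ refine $\PP$, and let $v\in P\in\PP$. The exposure of $v$ for $\QQ$ is at most its exposure for $\PP$ plus its exposure in $G[P]$ for the restriction of $\QQ$ to $P$.
\item If $\PP$ is $(k,w)$-flexible, then replacing a part $P$ by a $(k',w')$-flexible partition of $G[P]$ gives a $(k+k',w+w')$-flexible partition.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), multiply the lengths by $d^3$. For (b), a path from $v$ that leaves its part of $\QQ$ either leaves $P$ or lies in $G[P]$. For (c), combine the two length functions on $P$ by taking the square root of the sum of their squares, and apply (b).
\end{proof}

We use two known results. The first says that edge-weighted $K_h$-minor-free graphs have Assouad--Nagata dimension at most $2$.

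\begin{theorem}[Liu~\cite{Liu}; see also Distel~\cite{DistelAN}]\label{nagata}
There is $c\in\NN$, depending only on $h$, with the following property. For every $r>0$, every $K_h$-minor-free graph with positive edge lengths has a partition into sets of diameter at most $cr$, and these sets can be $3$-coloured so that distinct sets of the same colour are at distance greater than $r$.
\end{theorem}

The second is the Lov\'asz Local Lemma; see \cite[Lemma~5.1.1]{AS}.

\begin{theorem}\label{LLL}
Let $(\mathcal{E}_x)$ be a finite family of events, each determined by a specified subset of a family of independent random variables. Suppose there are numbers $z_x\in(0,1)$ with $\Pr(\mathcal{E}_x)\leq z_x\prod_y(1-z_y)$ for each $x$, where $y$ ranges over the other events that share a variable with $\mathcal{E}_x$. Then with positive probability none of the events occurs.
\end{theorem}

\section{Proofs}

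We begin with an outline. We split $V(G)$ into $B$ cells of prescribed sizes, where $B$ is a large constant, then split each cell into $B$ smaller cells, and so on. Cells are therefore named by words over an alphabet of size $B$. Before splitting a cell, we remove a few of its vertices, called its centre. If no edges ran between cells, then it would be enough to join each centre to everything below it, at a cost of $O(n)$ edges per level.

Edges between cells cannot be avoided, so a centre must also be joined to what lies below the neighbouring cells. We can afford only $O(1)$ possible neighbours for an average word, however many earlier cuts its cell might touch. To arrange this, we reserve a small fraction of the letters. The vertices near an earlier cut form the collar of their cell. They receive reserved letters, which are chosen to change only slightly across the cut (Lemma~\ref{labels}). A cut made $\ell$ levels earlier then matters only to words ending in $\ell$ reserved letters, and these words are rare.

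The collars fit into the reserved cells only if they shrink quickly enough. This is where flexibility is used. At each level we scale up the length function, which thins the collars and raises the energy. The increased energy is shared among so many new cells that the centres remain of bounded size on average. The rest of each cell, its core, is treated as a separate chunk and fills the new cells to their exact sizes (Lemma~\ref{exact}). Exactness matters, since losing a constant factor per level would cost a power of $n$.

Our first lemma finds a length function for which sets of small diameter are light. Statements of this kind, and the method of proof, are due to Biswal, Lee and Rao~\cite{BLR} and Kelner, Lee, Price and Teng~\cite{KLPT}. We need only a crude bound, which has a short proof.

\begin{lemma}\label{light}
Let $G$ be $K_h$-minor-free, let $\mu\geq0$ be vertex weights with total at most $1$, and let $0<\tau\leq1$. Then $G$ has a length function of energy at most $h^4\tau^{-\kappa}$ such that $\mu(A)<\tau$ for every set $A$ with $|A|\geq2$ and diameter at most $1$.
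\end{lemma}

\begin{proof}
We may assume that $\mu(V(G))=1$. A \emph{spider} consists of a vertex $v$, a set $A$ with $\mu(A)\geq\tau$, and a path $P_u$ from $u$ to $v$ for each $u\in A$. Its \emph{load} is the vector $y$ given by $y(w):=\mu(\{u\in A:w\in P_u\})$. If there is no spider, then each component has weight less than $\tau$, and any sufficiently small length function works.

Otherwise, let $y^*$ be the point of least Euclidean norm in the convex hull of the loads, and let $\eta:=\|y^*\|^2$. Then $\langle y^*,y\rangle\geq\eta$ for every load $y$. Fix a distribution on spiders whose expected load is $y^*$. We claim that $\eta\geq2h^{-4}\tau^\kappa$.

Independently choose vertices $u_1,\dots,u_h$ according to $\mu$, and a random spider for each edge $e$ of $K_h$. Let $A_e$ be the set of this spider. By Jensen's inequality, with probability at least $(\tau^h)^{\binom h2}\geq\tau^\kappa$, every $u_i$ lies in every $A_e$. For $i\in e$, let $P_{i,e}$ be the path of the spider for $e$ that starts at $u_i$, or the empty set if $u_i\notin A_e$. So $\Pr(w\in P_{i,e})=y^*(w)$. If $i\neq j$ and $e\neq f$, then $P_{i,e}$ and $P_{j,f}$ are independent, and hence meet with probability at most $\eta$. There are fewer than $h^4/2$ such pairs. If the claim fails, then in some outcome all the paths are nonempty and all these pairs are disjoint.

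In this outcome, consider $e=ij$ with $i<j$. The paths $P_{i,e}$ and $P_{j,e}$ have a common end. Also $u_j\notin P_{i,e}$, since $u_j\in P_{j,f}$ for another edge $f$ at $j$. Shorten $P_{j,e}$ so that it stops just before it first meets $P_{i,e}$. After doing this for each $e$, the sets $\bigcup_{e\ni i}V(P_{i,e})$ are connected, pairwise disjoint, and pairwise adjacent. This gives a $K_h$-minor, so the claim holds.

Let $\omega$ be $y^*/\eta$ plus a small positive constant. Since $y^*/\eta$ has squared norm $1/\eta$, the energy bound holds. Suppose that $A$ lies in one component, $|A|\geq2$, and $\mu(A)\geq\tau$. Form a spider from shortest paths to some $v\in A$, and let $y$ be its load. Then
$$\sum_{u\in A}\mu(u)\,\omega(V(P_u))=\langle\omega,y\rangle>1,$$
so $\omega(V(P_u))>1$ for some $u\in A$. If $u\neq v$, then $\dist(u,v)>1$. If $u=v$, then every other vertex of $A$ is at distance greater than $1$ from $v$. Either way, $A$ has diameter greater than $1$.
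\end{proof}

The next lemma will supply the letters for the collars. Random radii are a standard tool (see Linial and Saks~\cite{LS}), and staggering them is a form of Ostrand's trick~\cite{Ostrand} from dimension theory. Krauthgamer and Lee~\cite{KL} also combined locally generated random coordinates with the Local Lemma, as we do later.

\begin{lemma}\label{labels}
Let $G$ be a $K_h$-minor-free graph with a length function, and let $m,q\in\NN$. There are a random map $\sigma:V(G)\to[q]^m$ and random variables $\xi(v)\geq1$ such that:
\begin{enumerate}[label=(\alph*),nosep]
\item if $\dist(u,v)\leq1$, then $\sigma(u)$ and $\sigma(v)$ differ in at most three coordinates;
\item the exposure of $v$ for the partition into fibres of $\sigma$ is at most $\xi(v)$, and $\E\,\xi(v)^2\leq100m^2$;
\item $\sigma(v)$ is uniform on $[q]^m$ and independent of $\xi(v)$;
\item each pair $(\sigma(v),\xi(v))$ is determined by a specified subset of one family of independent variables, and these subsets are disjoint for vertices at distance greater than $8m(c+1)$.
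\end{enumerate}
Moreover, $G$ has a partition into sets of diameter at most $8(c+1)$ with total exposure at most $10|V(G)|$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{nagata} with $r=8m$. Call the nonempty sets \emph{clusters}, and order them arbitrarily. A cluster $C$ is \emph{near} $v$ if $\dist(v,C)\leq4m$. At most one cluster of each colour is near $v$. Two vertices near a common cluster are at distance at most $8m(c+1)$.

For each cluster $C$ and each $p\in[m]$, choose a radius $r_{C,p}$ in the real interval $[3p-3,3p-2]$ and a digit $a_{C,p}\in[q]$, all uniformly and independently. The \emph{$p$-owner} of $v$ is the first cluster $C$ with $\dist(v,C)\leq r_{C,p}$. It exists and is near $v$. Let the $p$-th coordinate of $\sigma(v)$ be $a_{C,p}$, where $C$ is the $p$-owner of $v$. Let
$$\xi(v):=1+\sum_{p\in[m]}\ \sum_{C\text{ near }v}|\dist(v,C)-r_{C,p}|^{-1/3}.$$
Only the variables of clusters near $v$ are involved, which gives (d). Conditioning on the radii gives (c).

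Suppose that $\dist(u,v)\leq1$ and that $u,v$ have different $p$-owners. Then for some cluster $C$, the radius $r_{C,p}$ lies between $\dist(u,C)$ and $\dist(v,C)$. This cluster is near $v$. For a given $C$ this happens for at most one $p$, since the radii of $C$ are at least $2$ apart. This proves (a). We also have $\dist(u,v)\geq|\dist(v,C)-r_{C,p}|$. So $\xi(v)$ bounds the exposure of $v$ when vertices are partitioned by their list of owners, and hence also when they are partitioned by $\sigma$.

If $r$ is uniform on an interval of length $1$, then for every real $t$,
\begin{equation}\label{integral}
\E\,|t-r|^{-2/3}\leq2\int_0^{1/2}x^{-2/3}\,dx<9.
\end{equation}
By Minkowski's inequality, $(\E\,\xi(v)^2)^{1/2}\leq1+9m\leq10m$. This proves (b). For the last statement, take $m=1$ and partition by owners. The expected total exposure is at most $10|V(G)|$.
\end{proof}

We now obtain flexible partitions with exactly prescribed sizes. Only a few small chunks need to be refined at each scale, and flexibility lets us spend very little energy on them.

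\begin{lemma}\label{exact}
For all $B\in\NN$ and $0<\eps<1$, there is $\gamma=\gamma(h,B,\eps)$ with the following property. Let $G$ be a $K_h$-minor-free graph with $n\geq1$ vertices, let $\mu:V(G)\to[0,\eps]$ have total at most $1$, and let $n_1,\dots,n_B\geq0$ be integers with sum $n$. Then $G$ has a $(\gamma,\eps n)$-flexible partition $P_1,\dots,P_B$ with $|P_a|=n_a$ and $\mu(P_a)\leq n_a/n+4\eps$ for each $a$.
\end{lemma}

\begin{proof}
Let $c':=64(c+1)^2h^4$. Multiplying the lengths in Lemma~\ref{light} by $8(c+1)$ and using the last statement of Lemma~\ref{labels} gives the following.
\begin{quote}
$(*)$ For $0<\tau\leq1$, every $K_h$-minor-free graph $H$ with nonnegative weights of total at most $1$ has a $(c'\tau^{-\kappa},10|V(H)|)$-flexible partition in which each part with at least two vertices has weight less than $\tau$.
\end{quote}

Let $\alpha:=\mu(V(G))/n\leq\eps$, and let $\delta(A):=\mu(A)-\alpha|A|$. Apply $(*)$ to $G$ with weights $(\mu+\alpha)/2$ and $\tau=\eps/2$. Each part $Q$ has $\mu(Q)\leq\eps$ and $\alpha|Q|\leq\eps$, so $|\delta(A)|\leq\eps$ for all $A\subseteq Q$. Since $\delta(V(G))=0$, we can order the parts so that every initial union has $|\delta|\leq\eps$: take next a part with $\delta\leq0$ if the current sum is nonnegative, and one with $\delta\geq0$ otherwise. In any ordering of the vertices that refines this order, every interval has $|\delta|\leq4\eps$.

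The parts now occupy consecutive intervals of $[n]$. Divide $[n]$ also into consecutive target intervals of sizes $n_1,\dots,n_B$. Call a part \emph{unsettled} if it meets more than one target interval. There are at most $B$ such parts. In round $j=1,2,\dots$, replace each unsettled part $Q$ by the partition of $G[Q]$ given by $(*)$ with weights $1/|Q|$ and $\tau=1/4$, with the new parts in any order.

An unsettled part in round $j$ has at most $4^{1-j}n$ vertices, so the process ends. By Observation~\ref{flex}(a) with $d=2^{-j}$, each partition used in round $j$ is $(c'4^\kappa2^{-6j},\,40\cdot2^{-j}n)$-flexible. By Observation~\ref{flex}(c), the final partition is
$$\big(c'(2/\eps)^\kappa+Bc'4^\kappa,\ (10+40B)n\big)\text{-flexible}.$$
Merge the parts in the $a$-th target interval to form $P_a$. Then $|P_a|=n_a$ and $\mu(P_a)\leq\alpha n_a+4\eps\leq n_a/n+4\eps$. Finally, apply Observation~\ref{flex}(a) with $d=(10+40B)/\eps$.
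\end{proof}

Next we construct the universal graph. Fix integers $n\geq1$ and $\Delta\geq2$. The following constants depend only on $h$:
\begin{gather*}
s:=20\kappa+21,\qquad m:=6s+7,\qquad D:=8m(c+1),\qquad q:=\max(2m^3,\,13000m,\,D),\\
B:=q^{m+s},\qquad \lambda:=q^{s+1},\qquad \Lambda:=\lambda^3,\\
\gamma_1:=4D^2h^4(2B^5)^\kappa,\qquad \gamma_2:=\gamma\big(h,B,\tfrac1{36B}\big),\qquad \Gamma:=\gamma_1+\gamma_2+1.
\end{gather*}
They satisfy
\begin{equation}\label{constants}
\lambda q^m=qB,\qquad \Lambda^2=q^{m-1},\qquad D\leq\Lambda,\qquad B\leq\Lambda^4.
\end{equation}

Let $\Sigma$ be an alphabet of size $B$ with $[q]^m\subseteq\Sigma$. The letters in $[q]^m$ are \emph{reserved}. Two letters are \emph{close} if both are reserved and they differ in at most three coordinates. Each letter is close to at most $m^3q^3\leq q^4/2$ letters. Words $x,y$ of equal length are \emph{compatible}, written $x\approx y$, if $x=y$ or if their letters are close in every position after the first position where they differ. This relation is symmetric. Let $t(x):=q^{4\ell}$, where $\ell$ is the length of the longest suffix of $x$ consisting of reserved letters.

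For words $x$ and letters $a$, with $\varnothing$ the empty word, define
\begin{gather*}
F(x):=\sum_{y\approx x}t(y)^\kappa,\qquad M(\varnothing):=1,\qquad M(xa):=\tfrac12M(x)+\Gamma F(x),\\
S(x):=\lceil4\Lambda^2M(x)+5\Gamma F(x)\rceil.
\end{gather*}
Here $M(x)$ will bound the energy on the cell $x$, and $S(x)$ will bound the number of vertices that must go into its centre.

We define the cell sizes $N(x)$ and centre sizes $b(x)$ recursively, starting from $N(\varnothing):=n$. Call $x$ \emph{large} if $N(x)>2S(x)$. Let $b(x):=S(x)$ if $x$ is large, and $b(x):=N(x)$ otherwise. Fix integers $N(xa)$, for $a\in\Sigma$, that are as equal as possible and have sum $N(x)-b(x)$. Since $S(x)\geq B$, every large $x$ satisfies
\begin{equation}\label{children}
\frac{N(x)}{4B}\leq N(xa)\leq\frac{2N(x)}{B}.
\end{equation}
Let $L:=\lceil\log_Bn\rceil$. By induction, $N(x)\leq B^{L-i}$ for words of length $i\leq L$. So no word of length $L$ is large, and the numbers $b(x)$ over all words of length at most $L$ have sum $n$.

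Let $U$ be the graph whose vertex set is a disjoint union of sets $U_x$ of size $b(x)$, one for each such word, with the following edges. Write $y|_i$ for the prefix of $y$ of length $i$. For $x\in\Sigma^i$ and $y\in\Sigma^j$ with $i\leq j$, join all distinct $u\in U_x$ and $v\in U_y$ if
\begin{equation}\label{rule}
x\approx y|_i\qquad\text{and}\qquad B^{j-i-1}\leq(\Delta\,b(x))^2.
\end{equation}
Thus $U$ has $n$ vertices and depends only on $h$, $n$ and $\Delta$.

\begin{lemma}\label{compatible}
Every word $x$ is compatible with at most $2B\,t(x)$ words, and $\sum_{y\approx x}1/t(y)\leq2B$.
\end{lemma}

\begin{proof}
Consider the words $y\approx x$ whose first difference from $x$ is followed by exactly $\ell$ positions. There are at most $(B-1)(q^4/2)^\ell$ of them. For any such $y$, both $t(x)$ and $t(y)$ are at least $q^{4\ell}$. Summing over $\ell\geq0$ and including $y=x$ gives both bounds.
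\end{proof}

\begin{lemma}\label{count}
$U$ has $O_h(n\log\Delta)$ edges.
\end{lemma}

\begin{proof}
Let $\E_i$ denote the average over $\Sigma^i$. A fraction $q^{-s}$ of the letters is reserved, so
$$\E_i\,t^{5\kappa+5}\leq\sum_{\ell\geq0}q^{-s\ell}q^{(20\kappa+20)\ell}\leq2.$$
By Jensen's inequality with weights $1/t(y)$ and Lemma~\ref{compatible},
$$F(x)^5\leq(2B)^4\sum_{y\approx x}t(y)^{5\kappa+4}.$$
Each $y$ appears here for at most $2B\,t(y)$ words $x$. Hence $\E_iF^5\leq2(2B)^5$. Minkowski's inequality and the factor $\frac12$ in the definition of $M$ now give $\E_iM^5=O_h(1)$. Since $b\leq2S$, we also have $\E_ib^5=O_h(1)$. These bounds are uniform in $i$.

Let $g(y):=\sum_{x\approx y}b(x)^2$. By the Cauchy--Schwarz inequality and Lemma~\ref{compatible}, $g(y)^2\leq2B\sum_{x\approx y}t(x)b(x)^4$. Using Lemma~\ref{compatible} again, then $t^2\leq F$, and then H\"older's inequality,
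$$\E_i\,g^2\leq(2B)^2\,\E_i(t^2b^4)\leq(2B)^2\,\E_i(Fb^4)=O_h(1).$$
So $\sum_{y\in\Sigma^j}b(y)g(y|_i)=O_h(B^j)$ whenever $i\leq j$, by the Cauchy--Schwarz inequality.

Let $\beta_{ij}:=\min(1,\Delta B^{-(j-i-1)/2})$. If the second condition of \eqref{rule} holds, then $\beta_{ij}b(x)\geq1$, and so $b(x)\leq\beta_{ij}b(x)^2$. Thus the number of edges arising from the pair $i\leq j$ is at most
$$\beta_{ij}\sum_{y\in\Sigma^j}b(y)g(y|_i)=O_h(\beta_{ij}B^j).$$
The result follows since $\sum_{i\leq j}\beta_{ij}=O(\log\Delta)$ for each $j$, and $\sum_{j\leq L}B^j=O_h(n)$.
\end{proof}

It remains to embed graphs in $U$. An \emph{$i$-state} consists of a $K_h$-minor-free graph $G$ of maximum degree at most $\Delta$, a partition $(V_x:x\in\Sigma^i)$ of $G$, and a length function $\omega$ on $G$, such that for all $x,y\in\Sigma^i$:
\begin{enumerate}[label=(S\arabic*),nosep]
\item $|V_x|=N(x)$;
\item if $u\in V_x$ and $v\in V_y$ are adjacent or at distance at most $1$, then $x\approx y$;
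\item $\omega^2(V_x)\leq M(x)$;
\item the total exposure of $V_x$ is at most $N(x)$.
\end{enumerate}
Our main lemma carries out one level of the recursion.

\begin{lemma}\label{step}
Let $(G,(V_x),\omega)$ be an $i$-state. There are sets $X_x\subseteq V_x$ with $|X_x|=b(x)$, and an $(i+1)$-state $(G',(V_{xa}),\omega')$ with $G'=G-\bigcup_xX_x$ and $V_{xa}\subseteq V_x$, such that each $v\in V(G')$ satisfies:
\begin{enumerate}[label=(\alph*),nosep]
\item $\Lambda\omega(v)\leq\min(1,\omega'(v))$;
\item $\omega'(v)^2\geq1/(\Delta\,b(x))$ whenever $v$ has a neighbour in $X_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e(v)$ be the exposure of $v$ in the given state. For $x\in\Sigma^i$ and $v\in V_x$, let
$$\phi(v):=\frac{e(v)}{N(x)}+\frac{\omega(v)^2}{M(x)}\qquad\text{and}\qquad\tau_x:=\frac1{B^5t(x)}.$$
By (S3) and (S4), $\phi(V_x)\leq2$.

\medskip\noindent\emph{The centres.}
For each $x$ with $V_x\neq\emptyset$, let $W_x:=\bigcup_{y\approx x}V_y$. Apply Lemma~\ref{light} to $G[W_x]$, with weights $\phi/2$ on $V_x$ and $0$ elsewhere, and with $\tau=\tau_x/2$. Multiply the resulting lengths by $2D$. This gives a length function $\omega_x$ on $G[W_x]$ of energy at most $\gamma_1t(x)^\kappa$. Under $\omega_x$, every $A\subseteq V_x$ with $|A|\geq2$ and diameter at most $2D$ has $\phi(A)<\tau_x$. Extend each $\omega_x$ by zero, and define $\widehat\omega>0$ by
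$$\widehat\omega^2:=\Lambda^2\omega^2+\sum_x\omega_x^2.$$
The final sum contributes at most $\gamma_1F(x)$ to the energy on $V_x$.

At most $2B^5t(x)\leq\Gamma F(x)$ vertices of $V_x$ have $\phi(v)>\tau_x$. At most $4\Lambda^2M(x)+4\gamma_1F(x)$ have $\widehat\omega(v)>\frac12$. Since $b(x)$ is $S(x)$ or $|V_x|$, we can choose $X_x\subseteq V_x$ of size $b(x)$ containing all these vertices. This defines $G'$. Let $V'_x:=V_x\setminus X_x$. If $x$ is not large, then $V'_x=\emptyset$, and we set $V_{xa}:=\emptyset$ for all $a$. So consider large words $x$ from now on.

For the rest of the proof, $\dist$ denotes distance in $G'$ under $\widehat\omega$. Every edge of $G'$ has length at most $1$. We claim that for each $v\in V'_x$,
\begin{equation}\label{ball}
\phi\big(\{u\in V'_x:\dist(u,v)\leq D\}\big)\leq\tau_x.
\end{equation}
Indeed, a path from $v$ of $\widehat\omega$-length at most $D$ has $\omega$-length at most $D/\Lambda\leq1$. By (S2), it lies in $G[W_x]$, where its $\omega_x$-length is at most $D$. So the set in \eqref{ball} has diameter at most $2D$ under $\omega_x$. The claim follows from the choice of $\omega_x$, or from the choice of $X_x$ if the set is $\{v\}$.

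\medskip\noindent\emph{The collars.}
For $v\in V'_x$, let $\rho(v):=\dist(v,V(G')\setminus V'_x)$. Since $\widehat\omega\geq\lambda^3\omega$, we have $\rho(v)^{-1/3}\leq e(v)/\lambda$. Given $r_x\in[1,2]$, define the \emph{collar} $Z_x:=\{v\in V'_x:\rho(v)\leq r_x\}$ and the \emph{core} $I_x:=V'_x\setminus Z_x$. The function $\rho$ is $1$-Lipschitz on $V'_x$. So for the partition of $G'$ into all collars and cores, the exposure of $v\in V'_x$ under $\widehat\omega$ is at most
$$f(v):=\rho(v)^{-1/3}+|\rho(v)-r_x|^{-1/3},$$
where $f(v)=0$ if $\rho(v)=\infty$. Let
$$\psi(v):=\frac{\lambda f(v)}{N(x)}+\frac{\omega(v)^2}{M(x)}.$$

Choose $r_x$ uniformly at random. The second term of $f(v)$ has $L^2$-norm at most $5\rho(v)^{-1/3}$. This follows from \eqref{integral} if $\rho(v)\leq4$, and from $|\rho(v)-r_x|\geq\rho(v)/2$ otherwise. Hence $\psi(v)$ has $L^2$-norm at most $6\phi(v)$, and $\E\,\psi(V'_x)\leq12$. Let $R_x$ be the set of ordered pairs $(u,v)$ of vertices in $V'_x$ with $\dist(u,v)\leq D$, including those with $u=v$. By the Cauchy--Schwarz inequality and \eqref{ball}, $\E\sum_{(u,v)\in R_x}\psi(u)\psi(v)\leq72\tau_x$. By Markov's inequality, we can fix $r_x$ so that
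\begin{equation}\label{psi}
\psi(V'_x)\leq36\qquad\text{and}\qquad\sum_{(u,v)\in R_x}\psi(u)\psi(v)\leq216\tau_x.
\end{equation}
In particular, $\psi(v)\leq(216\tau_x)^{1/2}\leq1/B$ for each $v\in V'_x$.

\medskip\noindent\emph{Splitting the collars.}
Apply Lemma~\ref{labels} to the whole of $G'$ with $\widehat\omega$, obtaining $\sigma$ and $\xi$. For $a\in\Sigma$, let
$$Z_{x,a}:=\{v\in Z_x:\sigma(v)=a\}\qquad\text{and}\qquad Y_{x,a}:=\sum_{v\in Z_{x,a}}\psi(v)\xi(v).$$
The set $Z_{x,a}$ is empty unless $a$ is reserved. By Lemma~\ref{labels}(b),(c) and \eqref{psi}, $\E\,Y_{x,a}\leq360mq^{-m}$. Vertices at distance greater than $D$ contribute independently to $Y_{x,a}$, by Lemma~\ref{labels}(d). So the variance of $Y_{x,a}$ is at most
$$\sum_{(u,v)\in R_x}\psi(u)\psi(v)\,\E\big(\xi(u)\xi(v)\big)\leq21600m^2\tau_x.$$
Let $\mathcal{E}_x$ be the event that $Y_{x,a}>361mq^{-m}$ for some $a$. By Chebyshev's inequality and a union bound over the reserved letters,
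$$\Pr(\mathcal{E}_x)\leq21600q^{3m}\tau_x\leq\frac1{8B\,t(x)}.$$

If $\mathcal{E}_x$ and $\mathcal{E}_y$ share a variable, then $\dist(Z_x,Z_y)\leq D\leq\Lambda$, so $x\approx y$ by (S2). Let $z_x:=1/(4B\,t(x))$. By Lemma~\ref{compatible}, $\prod_{y\approx x}(1-z_y)\geq\frac12$. Thus Theorem~\ref{LLL} applies, and we fix an outcome in which no $\mathcal{E}_x$ occurs.

Each $v\in Z_x$ has $\rho(v)\leq2$, and so $f(v)\geq\frac12$. Since $\xi(v)\geq1$, this gives $1\leq f(v)+\xi(v)\leq3f(v)\xi(v)$. By \eqref{constants} and the choice of $q$,
\begin{equation}\label{collar}
|Z_{x,a}|\leq\sum_{v\in Z_{x,a}}\big(f(v)+\xi(v)\big)\leq\frac{3N(x)}{\lambda}Y_{x,a}\leq\frac{1083mN(x)}{qB}\leq\frac{N(x)}{12B}.
\end{equation}

\medskip\noindent\emph{Splitting the cores.}
Let $n_a:=N(xa)-|Z_{x,a}|$. These integers have sum $|I_x|$, and they are nonnegative by \eqref{children} and \eqref{collar}. Also $|I_x|\geq N(x)/2-N(x)/12\geq N(x)/3$, so $n_a/|I_x|\leq6/B$. Apply Lemma~\ref{exact} to $G'[I_x]$ with weights $\psi/36$ and $\eps=1/(36B)$. We obtain a $(\gamma_2,N(x)/(36B))$-flexible partition $(I_{x,a}:a\in\Sigma)$ with
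\begin{equation}\label{core}
|I_{x,a}|=n_a\qquad\text{and}\qquad\psi(I_{x,a})\leq220/B.
\end{equation}
Let $\nu$ agree on each core with a length function that witnesses this flexibility, and let $\nu$ be zero on the collars. Define $V_{xa}:=Z_{x,a}\cup I_{x,a}$, and define $\omega'>0$ by
$$\omega'(v)^2:=\widehat\omega(v)^2+\nu(v)^2+\sum_{y\,:\,v\text{ has a neighbour in }X_y}\frac1{\Delta\,b(y)},$$
where $y$ ranges over $\Sigma^i$. Then (S1) and (b) hold by construction. So does (a), since $\Lambda\omega\leq\widehat\omega\leq\min(\frac12,\omega')$ on $G'$. We check the remaining conditions.

For (S2), suppose that $u\in V_{xa}$ and $v\in V_{ya'}$ are adjacent or at distance at most $1$ under $\omega'$. In both cases $\dist(u,v)\leq1$, so $x\approx y$ by (S2) for the given state. If $x=y$, then $xa\approx ya'$. Otherwise $\rho(u),\rho(v)\leq1$, so both vertices lie in collars. Then $a$ and $a'$ are close by Lemma~\ref{labels}(a), and again $xa\approx ya'$.

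For (S3), note that $\psi(V_{xa})\leq Y_{x,a}+220/B\leq362mq^{-m}$. By \eqref{constants},
$$\Lambda^2\omega^2(V_{xa})\leq\Lambda^2M(x)\psi(V_{xa})\leq\frac{362m}{q}M(x)\leq\tfrac12M(x).$$
Each set $X_y$ has at most $\Delta\,b(y)$ neighbours, and it has a neighbour in $V_x$ only if $y\approx x$. So the last term in the definition of $\omega'$ contributes at most $F(x)$ on $V_{xa}$. The energy of $\omega'$ on $V_{xa}$ is therefore at most
$$\tfrac12M(x)+\gamma_1F(x)+\gamma_2+F(x)\leq M(xa).$$

For (S4), apply Observation~\ref{flex}(b) to the partition into collars and cores, refined into the sets $Z_{x,a}$ and $I_{x,a}$. By Lemma~\ref{labels}(b) and \eqref{collar}, the total exposure of $Z_{x,a}$ under $\omega'$ is at most $N(x)/(12B)$. By \eqref{core}, that of $I_{x,a}$ is at most
$$f(I_{x,a})+\frac{N(x)}{36B}\leq\frac{220N(x)}{\lambda B}+\frac{N(x)}{36B}\leq\frac{N(x)}{12B}.$$
Merging parts does not increase exposures. So the total exposure of $V_{xa}$ is at most $N(x)/(6B)$, which is at most $N(xa)$ by \eqref{children}.
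\end{proof}

\begin{theorem}\label{degree}
Let $h\geq3$ and $2\leq\Delta<n$ be integers. Some graph with exactly $n$ vertices and $O_h(n\log\Delta)$ edges is universal for the $n$-vertex $K_h$-minor-free graphs of maximum degree at most $\Delta$. Every universal graph for this family, on any number of vertices, has $\Omega(n\log\Delta)$ edges.
\end{theorem}

\begin{proof}
By Lemma~\ref{count}, for the upper bound it suffices to show that $U$ contains each graph $G$ in the family. The partition of $G$ with one part, together with any length function of energy at most $1$, is a $0$-state. Apply Lemma~\ref{step} for $i=0,\dots,L$, and let $\omega^{(i)}$ be the length function of the $i$-state. The resulting sets $X_x$ are disjoint and have sizes $b(x)$, so they partition $V(G)$. Map each $X_x$ bijectively to $U_x$.

Let $uv\in E(G)$ with $u\in X_x$ and $v\in X_y$, where $x\in\Sigma^i$, $y\in\Sigma^j$ and $i\leq j$. In the $i$-state we have $u\in V_x$ and $v\in V_{y|_i}$, so $x\approx y|_i$ by (S2). The second condition of \eqref{rule} is immediate if $j\leq i+1$. If $j\geq i+2$, then since $v$ belongs to the $j$-state, Lemma~\ref{step}(a),(b) give
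$$1\geq\Lambda\,\omega^{(j-1)}(v)\geq\Lambda^{j-i-1}\omega^{(i+1)}(v)\geq\Lambda^{j-i-1}(\Delta\,b(x))^{-1/2}.$$
As $B\leq\Lambda^4$, it follows that $B^{j-i-1}\leq(\Delta\,b(x))^2$. So $uv$ is mapped to an edge of $U$.

The lower bound is the usual argument with stars (see~\cite{EJM}). For each $d\in[\Delta]$, the family includes a forest with $\lfloor n/(d+1)\rfloor$ vertices of degree $d$. So a universal graph has at least $n/(2d+2)$ vertices of degree at least $d$. Its degree sum is therefore at least $\sum_{d=1}^{\Delta}n/(2d+2)=\Omega(n\log\Delta)$.
\end{proof}

Taking $\Delta=n-1$ in Theorem~\ref{degree} proves Theorem~\ref{main}, the cases $h\leq2$ and $n\leq2$ being trivial.

\end{document}
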